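\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\JC}{\mathrm{JC}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\im}{\operatorname{im}}

\title{The Hessian conjecture in dimension four\\ is equivalent to the plane Jacobian conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a complex polynomial in four variables with nonzero constant Hessian determinant has, in suitable affine coordinates, one of the forms
\[
x_1P(x_3,x_4)+x_2Q(x_3,x_4)+R(x_3,x_4),\qquad x_1x_4+u(x_2,x_3,x_4).
\]
It follows that the last open case of the Hessian conjecture is equivalent to the last open case of the Jacobian conjecture, degree by degree and over every field of characteristic zero. With the known bounds for the plane, this proves the four-dimensional Hessian conjecture up to degree $108$; it was known up to degree $4$. We also prove the Hessian conjecture in Lorentzian signature, in all dimensions and degrees.
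\end{abstract}

\section{Introduction}

A \emph{Keller map} is a polynomial self-map of affine space with nonzero constant Jacobian determinant. The Jacobian conjecture $\JC_n$ says that Keller maps in $n$ variables are polynomial automorphisms. We call a polynomial $f$ a \emph{potential} if $\det\Hess f$ is a nonzero constant. The Hessian conjecture $\HC_n$ of Meng \cite{Meng} says that the gradient of a potential in $n$ variables is a polynomial automorphism.

\paragraph{Previous results.}
Dillen \cite{Dil} proved $\HC_2$ and de Bondt \cite{dB} proved $\HC_3$. In 2026 Alp\"oge \cite{Alp} disproved $\JC_n$ for $n\ge3$, and Meng and Yang \cite{MY} disproved $\HC_n$ for $n\ge5$. Only $\JC_2$ and $\HC_4$ remain. The known link between them is the implication $\HC_4\Rightarrow\JC_2$, obtained by doubling the variables \cite{Meng,dBE}. Ni \cite{Ni} proved $\HC_4$ in degree at most four. For real potentials with Lorentzian Hessian in four variables, Liu \cite{Liu} proved it in degree at most five and for several special classes, including those with a constant second derivative in some direction.

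\paragraph{New results.}
Our main theorem has no restriction on the degree.

\begin{theorem}\label{main}
A polynomial $f\in\C[x_1,\dots,x_4]$ is a potential if and only if, in suitable affine coordinates, it has one of the following forms:
\begin{itemize}
\item[\rm(A)] $f=x_1P(x_3,x_4)+x_2Q(x_3,x_4)+R(x_3,x_4)$, where $(P,Q)$ is a plane Keller map;
\item[\rm(B)] $f=x_1x_4+u(x_2,x_3,x_4)$, where $u_{x_2x_2}u_{x_3x_3}-u_{x_2x_3}^2\in\C^\times$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{equiv}
Let $K$ be a field of characteristic zero, and let $f\in K[x_1,\dots,x_4]$ be a potential whose gradient is not a polynomial automorphism. Then, after a linear change over $K$, $f$ has the form {\rm(A)} with $(P,Q)$ a counterexample to $\JC_2$. Hence
\[
\HC_4\iff\JC_2 .
\]
More precisely, $\HC_4$ holds over $K$ in degree $\le d+1$ if and only if $\JC_2$ holds over $K$ in degree $\le d$.
\end{theorem}

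We do not decide $\JC_2$. Moh \cite{Moh} showed that a counterexample has degree greater than $100$. Guccione, Guccione, Horruitiner and Valqui \cite{GGHV} showed that it has degree at least $108$. Their bound gives the following.

\begin{corollary}
$\HC_4$ holds for all potentials of degree at most $108$.
\end{corollary}

The method also settles the Lorentzian case.

\begin{theorem}\label{lor}
Let $n\ge2$, and let $f$ be a real potential in $n$ variables whose Hessian has signature $(n-1,1)$. Then there are real affine coordinates $(x_1,y,x_n)$, $y\in\R^{n-2}$, in which
\begin{equation}\label{lorform}
f=x_1x_n+\tfrac12\,y^{\mathsf T}A(x_n)y+b(x_n)\cdot y+c(x_n).
\end{equation}
Here $A,b,c$ are polynomial, and $A$ is positive definite with constant determinant. In particular $\nabla f$ is a polynomial automorphism.
\end{theorem}

This gives the status of the real Hessian conjecture in every signature $(p,q)$. It is true if $\min(p,q)\le1$, the definite case being classical. The example of \cite{MY} is real, so up to sign it has signature $(3,2)$. Adding terms $\pm t^2$ in new variables shows that the conjecture is false if $\min(p,q)\ge2$ and $p+q\ge5$. In signature $(2,2)$ it is equivalent to $\JC_2$ for Keller maps with real coefficients.

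\paragraph{Method.}
We study the polynomials obtained by contracting the higher derivatives of $f$ with the inverse Hessian. If these do not all vanish, then $f$ degenerates to a potential with the same property and a large affine symmetry group (Section~\ref{s2}). In four variables there is no such potential (Section~\ref{s5}). So all the contractions vanish, and the Hilbert--Mumford criterion gives an isotropic flag at each point. Differentiating this flag yields (A) or (B) (Section~\ref{s4}). The null cone of Taylor jets was used for a different purpose by Gressman \cite{Gre}.

\paragraph{Conventions and quoted results.}
We write $g=g_x$ for the Hessian of $f$ at $x$, viewed as a bilinear form. We write $f\equiv f'$ if $f-f'$ is affine, and call $f$ quadratic if $\deg f\le2$. A \emph{translation} of $f$ is a constant vector $v\ne0$ such that $\partial_vf$ is affine. It is \emph{isotropic} if also $\partial_v^2f=0$. Taking $\partial_1=\partial_v$ and $x_n=\partial_vf$, we see that a potential has an isotropic translation if and only if, in suitable affine coordinates,
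\begin{equation}\label{iso}
f=x_1x_n+u(x_2,\dots,x_n).
\end{equation}
For $v\neq0$ the polynomial $\partial_vf$ has no complex critical point. So if it is a polynomial in one linear form, it is affine.

We use standard facts on linear algebraic groups and their invariants \cite{Bor,PV}, and the following theorems.
\begin{itemize}
\item[(F1)] A complex potential in two or three variables has an isotropic translation \cite{Dil,dB}. (These papers show that the Hessian can be made zero below the antidiagonal. The antidiagonal entries are then constant, so the last basis vector is an isotropic translation.)
\item[(F2)] A real potential with definite Hessian is quadratic (J\"orgens--Calabi--Pogorelov \cite{Pog}).
\item[(F3)] Let a reductive group over $\Bbbk=\R$ or $\C$ act linearly, and let $w$ be a $\Bbbk$-rational vector at which all homogeneous invariants of positive degree vanish. Then a one-parameter subgroup defined over $\Bbbk$ contracts $w$ to $0$ (Hilbert--Mumford; see \cite{Bir,Kem} for $\R$).
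\item[(F4)] An injective polynomial self-map of $\C^n$ is a polynomial automorphism \cite{vdE}.
\end{itemize}

\section{Scalar invariants and a degeneration principle}\label{s2}

A \emph{scalar invariant} $I_f$ is a complete contraction of a product $f^{(j_1)}\otimes\dots\otimes f^{(j_s)}$ of derivative tensors, with $s\ge1$ and all $j_i\ge3$, by means of $g^{-1}$. If $f$ is a potential, then $g^{-1}$ is polynomial, so $I_f$ is a polynomial. Put $m=\frac12\sum(j_i-2)$, a positive integer. For an affine automorphism $\gamma$ and $c\in\C^\times$,
\begin{equation}\label{cov}
I_{c^{-1}f\circ\gamma}=c^m\,I_f\circ\gamma .
\end{equation}
We call a potential \emph{null} if all its scalar invariants vanish identically.

\begin{lemma}\label{known}
Potentials of the forms {\rm(A)}, {\rm(B)} and \eqref{lorform} are null.
\end{lemma}

\begin{proof}
Modulo affine functions, these forms are preserved when the origin is moved. So it suffices to evaluate the invariants at $0$. Their values there are unchanged by linear substitutions and depend continuously on $f$. It is therefore enough to reach a nondegenerate quadratic by limits of linear substitutions.

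In case (A), remove the affine part, substitute $(x_1/t,x_2/t,tx_3,tx_4)$ and let $t\to0$. For \eqref{iso}, replace $(x_1,x_n)$ by $(x_1/t,tx_n)$. The limit is $x_1x_n+u(x_2,\dots,x_{n-1},0)$, which is quadratic in case \eqref{lorform}. In case (B), (F1) gives $u(x_2,x_3,0)\equiv x_2x_3+h(x_3)$ after a linear change, and we repeat the step with $(x_2,x_3)$.
\end{proof}

Let $\widetilde H(f)$ be the algebraic group of complex affine automorphisms $\gamma$ such that $f\circ\gamma\equiv\chi(\gamma)f$ for some scalar $\chi(\gamma)$. Then $\chi$ is a character. Let $H(f)$ be the identity component. By \eqref{cov},
\begin{equation}\label{semi}
I_f\circ\gamma=\chi(\gamma)^{-m}I_f\qquad(\gamma\in H(f)).
\end{equation}

\begin{proposition}\label{degen}
Let $\Bbbk=\R$ or $\C$. Suppose there is a non-null potential over $\Bbbk$ in $n$ variables. Then there is such a potential $f$, of the same signature if $\Bbbk=\R$, for which every $H(f)$-invariant polynomial is constant.
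\end{proposition}

\begin{proof}
Let $d$ be the degree of the given potential and $q$ its quadratic part. Let $\mathcal W$ be the space of polynomials whose terms have degrees between $3$ and $d$. By Weyl's first fundamental theorem and Hilbert's finiteness theorem, the $O(q)$-invariants of $\mathcal W$ are generated by finitely many complete contractions $I^1,\dots,I^r$. Let $m_1,\dots,m_r$ be their exponents in \eqref{cov}.

We first recall the minimal-vector argument of \cite{KN,RS}. Fix a norm on $\mathcal W(\Bbbk)$. The vectors that have least norm in their $O(q)(\Bbbk)$-orbit form a closed cone $\mathcal M$. By (F3), the $I^i$ have no common zero on the unit sphere of $\mathcal M$. By compactness, $\|w\|\le C\max_i|I^i(w)|^{1/\deg I^i}$ on $\mathcal M$. A point of least norm in the closure of an orbit lies in $\mathcal M$. Hence:
\begin{itemize}
\item[$(*)$] a sequence in $\mathcal W(\Bbbk)$ on which the $I^i$ are bounded can be moved, term by term, to a bounded sequence by elements of $O(q)(\Bbbk)$.
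\end{itemize}

The group $G=\operatorname{Aff}_n(\C)\times\C^\times$ acts by $f\mapsto c^{-1}f\circ\gamma$ on polynomials of degree $\le d$ modulo affine functions. Consider the non-null potentials over $\Bbbk$ of degree $\le d$, with the signature of $q$ if $\Bbbk=\R$. Among them choose $f$ whose $G$-orbit $\mathcal O$ has least dimension.

Let $P$ be an $\widetilde H(f)$-invariant polynomial. Then
\[
\phi(c^{-1}f\circ\gamma)=P(\gamma(0))
\]
is a well-defined function on $\mathcal O$. It is continuous in the Euclidean topology, because the orbit map $G\to\mathcal O$ is a submersion.

Suppose $P$ is not constant. The points of $\Bbbk^n$ where some $I^i_f$ is nonzero are dense, so there is a sequence $p_j$ of such points with $|P(p_j)|\to\infty$. Choose $c_j>0$ with $\max_i|c_j^{m_i}I^i_f(p_j)|=1$. Choose $B_j\in GL_n(\Bbbk)$ with
\[
c_j^{-1}f(p_j+B_jy)\equiv q(y)+w_j(y),\qquad w_j\in\mathcal W(\Bbbk).
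\]
By \eqref{cov}, $\max_i|I^i(w_j)|=1$. By $(*)$, after changing the $B_j$ and passing to a subsequence, $w_j$ converges to some $w$.

Each $q+w_j$ has constant Hessian determinant $\det\Hess q$, and hence so does $q+w$. Also $\max_i|I^i(w)|=1$. Thus $q+w$ is a non-null potential over $\Bbbk$ with quadratic part $q$, and it lies in $\overline{\mathcal O}$. Orbits in $\overline{\mathcal O}\setminus\mathcal O$ have smaller dimension, so $q+w\in\mathcal O$. But then $P(p_j)=\phi(q+w_j)$ converges to $\phi(q+w)$, a contradiction.

So the $\widetilde H(f)$-invariants are constant. The $H(f)$-invariants are integral over them, and are therefore constant too.
\end{proof}

\section{Two sources of translations}

\begin{lemma}\label{ranktwo}
Let $f$ be a potential, and let $X$ be an affine vector field with a zero $p$ such that $Xf$ is affine. Then the linear part $A$ of $X$ is skew for $g_p$. If $A$ has rank two, every nonzero vector in $\im A$ is a translation of $f$.
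\end{lemma}

\begin{proof}
Take $p=0$ and remove the affine part of $f$. Then $Xf$ vanishes to second order, so $Xf=0$. The quadratic part of this equation says that $A$ is skew. If $A$ has rank two, then $Ax=g_0(v,x)u-g_0(u,x)v$ for a basis $u,v$ of $\im A$. Thus $g_0(v,x)\,\partial_uf=g_0(u,x)\,\partial_vf$, and so
\[
\partial_uf=\kappa\,g_0(u,x),\qquad \partial_vf=\kappa\,g_0(v,x)
\]
for a polynomial $\kappa$. The map $(\partial_uf,\partial_vf)$ is a submersion, so its zero set contains no hypersurface. Hence $\kappa$ is constant.
\end{proof}

\begin{lemma}\label{hyper}
Let $F:\C^n\to\C^n$ be a Keller map. Let $\ell_s$ and $\varphi_s$ be nonconstant affine functions depending holomorphically on $s$ in a disc. Suppose that the hyperplanes $\Pi_s=\{\ell_s=0\}$ are not all equal and that $F_s=\varphi_s\circ F$ vanishes on $\Pi_s$. Then every $F_s$ is affine.
\end{lemma}

\begin{proof}
Write $F_s=\ell_s\kappa_s$. As $dF_s$ has no zero, $\kappa_s$ has no zero on $\Pi_s$ and so is constant there. Rescale $\ell_s$ to make this constant $1$. With a dot for $d/ds$, we get
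\[
dF_s=d\ell_s\quad\text{and}\quad \dot F_s=\dot\ell_s\qquad\text{at the points of }\Pi_s .
\]
Note that $F$ restricts to a Keller map from $\Pi_s$ to $\Pi'_s=\{\varphi_s=0\}$, which has dense image.

Suppose first that the $\Pi_s$ are parallel; this includes the case $n=1$. Then $\dot\ell_s$ is constant on $\Pi_s$, so $\dot\varphi_s$ is constant on $\Pi'_s$. Hence the $\Pi'_s$ are parallel too, and each $F_s$ is constant on every $\Pi_t$. So $F_s$ is a polynomial in one linear form without critical points, and is affine.

Otherwise we use induction on $n$. Fix $t$ with $\dot\ell_t\notin\C\ell_t$; this excludes only a discrete set. Let $s$ range over a small disc on which $\Pi_s$ is not parallel to $\Pi_t$. At a point of $\Pi_s\cap\Pi_t$ the forms $dF_s,dF_t$ are independent, so $\varphi_s$ is nonconstant on $\Pi'_t$.

If the sets $\Pi_s\cap\Pi_t$ are not all equal, then $F_s|_{\Pi_t}$ is affine by induction. Suppose they all equal $B$. By analytic continuation, all the $\varphi_s$ vanish on $F(B)$. The affine functions vanishing on $F(B)$ form a space of dimension at most two. This space contains $\varphi_t$ and $\dot\varphi_t$, which are independent because $\dot F_t|_{\Pi_t}=\dot\ell_t|_{\Pi_t}\ne0$. So $F_s|_{\Pi_t}$ is a multiple of $\dot\ell_t|_{\Pi_t}$.

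In both cases, by analytic continuation, $F_s|_{\Pi_t}$ is affine for all $s$. If $\deg F_s\ge2$, the leading form of $F_s$ is therefore divisible by infinitely many nonproportional linear forms. This is impossible.
\end{proof}

\section{Null potentials in four variables}\label{s4}

\begin{proposition}\label{nullform}
A null potential on $\C^4$ has the form {\rm(A)} or {\rm(B)}.
\end{proposition}

\begin{proof}
For polynomials of the shapes (A) and (B), the Hessian determinants are $(P_{x_3}Q_{x_4}-P_{x_4}Q_{x_3})^2$ and $u_{x_2x_3}^2-u_{x_2x_2}u_{x_3x_3}$. So it suffices to find a constant plane that is isotropic for every $g_x$, or an isotropic translation. We may assume that $f$ is not quadratic.

Apply (F3) to the terms of degree $\ge3$ in the Taylor expansion at a point. We obtain integers $a\ge b\ge0$ and a basis $e_1,\dots,e_4$ with $g(e_1,e_4)=g(e_2,e_3)=1$ and all other pairings zero, with the following property. If $e_1,\dots,e_4$ are given the weights $a,b,-b,-a$, then
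\begin{equation}\label{wt}
f_{i_1\dots i_k}:=f^{(k)}(e_{i_1},\dots,e_{i_k})=0\quad\text{whenever $k\ge3$ and the total weight is $\ge0$.}
\end{equation}
For fixed $(a,b)$, the pairs (point, basis) satisfying these conditions form an algebraic set. There are countably many $(a,b)$, so one of these sets dominates $\C^4$. By generic smoothness it has a holomorphic section over some ball $\Omega$. Thus $a,b$ are now fixed, and the $e_i$ are holomorphic vector fields on $\Omega$.

Let $D_l$ be the ordinary derivative in the direction $e_l$, and write $D_le_i=\sum_j\omega_i^j(l)e_j$. Since $g(e_i,e_j)$ is constant,
\begin{equation}\label{dg}
f_{ijl}+g(D_le_i,e_j)+g(e_i,D_le_j)=0 .
\end{equation}
By \eqref{wt}, all $f_{ijl}$ with $i,j\le2$ vanish, except possibly $f_{224}$.

\medskip\noindent\emph{Case 1: $f_{224}$ is not identically zero.}
Then $a>2b$. Shrink $\Omega$ so that $f_{224}$ has no zero, and let $l\le3$. By \eqref{wt}, $f_{11l}=f_{22l}=f_{12l}=f_{13l}=0$. So \eqref{dg} gives
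\[
\omega_1^4(l)=\omega_2^3(l)=0,\qquad \omega_1^3(l)=-\omega_2^4(l),\qquad \omega_1^2(l)=-\omega_3^4(l).
\]
Also $f_{222l}=f_{223l}=0$ by \eqref{wt}. Applying $D_l$ to $f_{222}=0$ gives $3\omega_2^4(l)f_{224}=0$. Hence $D_le_2\in\langle e_1,e_2\rangle$. Applying $D_l$ to $f_{223}=0$, and using $f_{123}=0$, now gives $\omega_3^4(l)f_{224}=0$.

Put $\Pi=\langle e_1,e_2,e_3\rangle=e_1^\perp$. We have shown that $D_le_i\in\Pi$ and $D_le_1\in\langle e_1\rangle$ for $i,l\le3$. So $\Pi$ is integrable, its leaves are open pieces of affine hyperplanes, and the direction of $e_1$ is constant on each leaf.

Take a holomorphic curve $p(s)$ transverse to the leaves, and put $v(s)=e_1(p(s))$. Since $g(e_1,\Pi)=0$, the polynomial $\partial_{v(s)}f$ is constant on the leaf through $p(s)$, and hence on the hyperplane containing it. Lemma~\ref{hyper}, applied to $\nabla f$, shows that $\partial_{v(s)}f$ is affine. So $v(s)$ is an isotropic translation.

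\medskip\noindent\emph{Case 2: $f_{224}=0$ on $\Omega$.}
Now \eqref{dg} gives, for all $l$,
\[
\omega_1^4(l)=\omega_2^3(l)=0,\qquad \omega_1^3(l)=-\omega_2^4(l)=:\sigma_l .
\]
We show that all $\sigma_l$ vanish. The plane $\langle e_1,e_2\rangle$ is then constant. It is isotropic on $\Omega$, hence everywhere.

Let $t_k=\frac1{k!}\sum f_{i_1\dots i_k}y_{i_1}\cdots y_{i_k}$. This is a form in $y_1,\dots,y_4$ whose coefficients are functions on $\Omega$. In the rest of this proof $\partial_j=\partial/\partial y_j$. Differentiating the coefficients gives
\[
D_lt_k=\partial_lt_{k+1}+\sum_{i,j}\omega_i^j(l)\,y_i\partial_jt_k .
\]
Let $\mathfrak a$ be the ideal $(y_3,y_4)$, and put $\delta=y_1\partial_3-y_2\partial_4$. Let $m$ be the largest integer such that $t_3\in\mathfrak a^m$ at every point of $\Omega$. Then $m\in\{2,3\}$. The operator $y_i\partial_j$ preserves $\mathfrak a^m$ unless $i\le2<j$. So if $t_k\in\mathfrak a^m$ on $\Omega$, then
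\begin{equation}\label{rec}
\partial_lt_{k+1}+\sigma_l\,\delta t_k\in\mathfrak a^m\qquad(l=1,\dots,4).
\end{equation}
In particular all first partials of the form $t_{k+1}$ lie in $\mathfrak a^{m-1}$. As $m\ge2$, this gives $t_{k+1}\in\mathfrak a^m$. By induction, $t_k\in\mathfrak a^m$ and \eqref{rec} holds for all $k\ge3$.

Let $\bar t_k$ be the part of $t_k$ of degree exactly $m$ in $y_3,y_4$. Then \eqref{rec} says
\begin{equation}\label{recbar}
\sigma_l\,\delta\bar t_k=0\quad(l=1,2),\qquad \partial_l\bar t_{k+1}=-\sigma_l\,\delta\bar t_k\quad(l=3,4).
\end{equation}
Suppose some $\sigma_l$ is not identically zero. Work at a point where $\sigma_l\ne0$ and $\bar t_3\ne0$.

We claim that $\delta\bar t_3\ne0$. Otherwise $\partial_3\bar t_3=y_2\kappa$ and $\partial_4\bar t_3=y_1\kappa$ for a linear form $\kappa\in\mathfrak a$. Equality of mixed partials gives $y_2\partial_4\kappa=y_1\partial_3\kappa$. So $\kappa=0$ and $\bar t_3=0$, a contradiction.

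By \eqref{recbar}, $\sigma_1=\sigma_2=0$, so $\eta=\sigma_3y_3+\sigma_4y_4\ne0$. Suppose $\delta\bar t_k\ne0$. By \eqref{recbar}, $\bar t_{k+1}$ is nonzero and is killed by $\sigma_4\partial_3-\sigma_3\partial_4$. Hence $\bar t_{k+1}=\eta^m\psi(y_1,y_2)$ with $\psi\ne0$, and
\[
\delta\bar t_{k+1}=m\,\eta^{m-1}(\sigma_3y_1-\sigma_4y_2)\,\psi\ne0 .
\]
So $t_k\ne0$ for every $k\ge3$. This is impossible, since $f$ is a polynomial.
\end{proof}

\section{Every potential in four variables is null}\label{s5}

We identify the Lie algebra $\mathfrak n$ of a group $N$ of affine maps with a space of affine vector fields. Matrix units are written $E_{ij}$, so that $E_{ij}e_j=e_i$.

\begin{lemma}\label{slice}
Let $N$ be a unipotent group of affine maps of $\C^n$, $n\le4$, which acts freely and has dimension $r$. Then there are $n-r$ invariant polynomials with independent differentials at $0$.
\end{lemma}

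\begin{proof}
We use induction on $n$, and may assume $0<r<n$. By Engel's theorem there is a linear form $y\ne0$ such that $Xy$ is constant for all $X\in\mathfrak n$.

Suppose $y$ can be chosen with $X_0y=1$ for some $X_0\in\mathfrak n$. This is so if $r=1$, because a field $b+Ax$ without zeros has $b\notin\im A$. The stabilizer of $y$ is a normal subgroup of codimension one which acts freely on $\{y=0\}$. Each of its invariants $P$ on that hyperplane extends to the $N$-invariant polynomial $P(\exp(-y(x)X_0)x)$. We conclude by induction.

Otherwise $y$ is invariant and $r\ge2$. If $r=n-1$ we are done. The remaining case is $n=4$, $r=2$. A basis $X_1,X_2$ of $\mathfrak n$ then gives commuting divergence-free fields on each hyperplane $y=\text{const}$. Their cross product is nowhere zero and curl-free. So it is the gradient, along these hyperplanes, of a polynomial $P$ on $\C^4$. The invariants $y$ and $P$ have independent differentials.
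\end{proof}

\begin{proposition}\label{allnull}
Every potential on $\C^4$ is null.
\end{proposition}

\begin{proof}
Suppose not. Take $f$ as in Proposition~\ref{degen}, put $H=H(f)$, and fix a scalar invariant $I_f\ne0$. By Lemma~\ref{known}, $f$ is not of the form (A) or (B).

It follows that $f$ \emph{has no translation}. An isotropic one would give (B). A non-isotropic one would give $f=\frac12x_1^2+u(x_2,x_3,x_4)$ in suitable coordinates, and (F1) applied to $u$ would give an isotropic one.

The character $\chi$ is trivial on unipotent subgroups. So if $X\ne0$ generates a unipotent subgroup of $H$, then $Xf$ is affine. Such an $X$ has no zero. Otherwise its linear part would be nonzero, nilpotent and skew. Skew maps have even rank, so the rank would be two, and Lemma~\ref{ranktwo} would give a translation.

Hence the unipotent radical $N$ of $H$ acts freely. A Levi subgroup of $H$ is reductive, so it fixes a point. It therefore contains no nontrivial unipotent subgroup, and is a torus $T$. Thus $H=N\rtimes T$. Take a fixed point of $T$ as the origin and remove the affine part of $f$. Then $f\circ\gamma=\chi(\gamma)f$ for $\gamma\in T$.

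Let $U=\{X(0):X\in\mathfrak n\}$. For $y\in U$ there is a unique field $X_y(x)=y+L_yx$ in $\mathfrak n$. The matrices $L_y$ are nilpotent. The linear map $y\mapsto L_y$ is injective, since $f$ has no translation. Taking brackets gives
\begin{equation}\label{lsa}
[L_y,L_z]=L_{L_yz-L_zy}.
\end{equation}

\medskip\noindent\emph{Case 1: $\dim N<4$.}
By Lemma~\ref{slice}, the map $P\mapsto dP(0)$ sends the $N$-invariants onto the annihilator of $U$. This map is $T$-equivariant. So there are $N$-invariant $T$-eigenvectors $P_i$ whose differentials at $0$ form a basis of that annihilator.

Consider the $T$-characters of the $P_i$, together with that of $I_f$ if $I_f$ is not constant. A nontrivial relation among them with nonnegative integer coefficients would give a nonconstant $H$-invariant product. So they lie in an open half-space, and there is a one-parameter subgroup $\lambda$ of $T$ for which they all have negative weight.

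Write $f\circ\lambda(t)=t^\nu f$. By \eqref{semi}, $I_f$ has weight $-m\nu$. Hence $\nu\ge0$, whether or not $I_f$ is constant. Choose a basis with $\lambda(t)e_i=t^{\mu_i}e_i$ and $\mu_1\ge\dots\ge\mu_4$. The form $g_0$ pairs weight $j$ with weight $\nu-j$. There is at least one $P_i$, and all $dP_i(0)$ have negative weight. Therefore
\[
\mu_1+\mu_4=\mu_2+\mu_3=\nu,\qquad \mu_4<0,\qquad \mu_1>\nu,\qquad \mu_2\ge0,
\]
and $e_i\in U$ whenever $\mu_i\ge0$. For such $i$, the uniqueness of $X_{e_i}$ shows that $L_{e_i}$ raises weights by $\mu_i$.

Suppose $0$ is a weight. Then $\mu_3=0$ and $\mu_2=\nu$. If $\nu=0$, the generator of $\lambda$ has rank two and kills $f$, so Lemma~\ref{ranktwo} gives a translation. If $\nu>0$, the weights are distinct, so $L_{e_3}$ is diagonal and nilpotent, hence zero. Both are contradictions.

So $0$ is not a weight. Then $\nu$ is not a weight either, and $\mu_2>0$. The matrix $L_{e_1}$ kills all vectors of positive weight and all vectors of weight $\mu_4$. As $L_{e_1}\ne0$, we must have $\mu_4<\mu_3<0$ and $\mu_1+\mu_3=\mu_2$. Thus the weights are distinct and $L_{e_1}=cE_{23}$ with $c\ne0$.

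Similarly, $L_{e_2}$ kills $e_1$ and $e_3$, and $\mu_4<\mu_2+\mu_4<\mu_2$. So $L_{e_2}=\alpha E_{12}+\beta E_{34}$. Since $L_{e_1}e_2=L_{e_2}e_1=0$, equation \eqref{lsa} gives
\[
0=[L_{e_1},L_{e_2}]=c\beta E_{24}-c\alpha E_{13}.
\]
Hence $L_{e_2}=0$, a contradiction.

\medskip\noindent\emph{Case 2: $\dim N=4$.}
Now $U=\C^4$. We use the formalism of left-symmetric algebras, due to Koszul and Vinberg; compare \cite{Fox}. Write $g=g_0$. Differentiating the affine function $X_yf$ twice at $0$ gives
\begin{equation}\label{sym}
g(L_yz,u)+g(z,L_yu)=-f^{(3)}(y,z,u).
\end{equation}
So the left side is symmetric in $y,z,u$. By Engel's theorem we may assume that the four-dimensional Lie algebra $\mathfrak l=\{L_y\}$ lies in the algebra $\mathfrak u$ of strictly upper triangular matrices.

\smallskip\noindent\emph{Step 1: $E_{14}\in\mathfrak l$.}
A proper subalgebra of $\mathfrak u$ does not map onto the three-dimensional space $\mathfrak u/[\mathfrak u,\mathfrak u]$. So $\mathfrak l$ meets $[\mathfrak u,\mathfrak u]=\langle E_{13},E_{24},E_{14}\rangle$ in dimension at least two. Suppose $E_{14}\notin\mathfrak l$. Then $\mathfrak l$ contains elements congruent to $E_{13}$ and $E_{24}$ modulo $E_{14}$, and its image in $\mathfrak u/[\mathfrak u,\mathfrak u]$ has dimension two. So some element of $\mathfrak l$ has a nonzero $(1,2)$ or $(3,4)$ entry. Its bracket with one of the two elements above is a nonzero multiple of $E_{14}$, a contradiction.

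\smallskip\noindent\emph{Step 2: the basis can be chosen so that $\mathfrak l\subset\mathfrak u$ and}
\begin{equation}\label{norm}
L_{e_2}=E_{14},\qquad L_ye_2=y_4e_1\quad\text{for all }y.
\end{equation}
Write $E_{14}=L_v$. It is central, so \eqref{lsa} and injectivity give $L_yv=L_vy=y_4e_1$. In particular $v\notin\langle e_1\rangle$. If $v_4=0$, the flag $\langle e_1\rangle\subset\langle e_1,v\rangle\subset\ker x_4$ is invariant, and we take $e_2=v$.

If $v_4\ne0$, replace $e_4$ by $v$ and $e_1$ by $v_4e_1$. Then $L_ye_4\in\langle e_1\rangle$ for all $y$, so $\mathfrak l=\langle E_{12},E_{13},E_{23},E_{14}\rangle$. Now $E_{13}=L_{v'}$ is also central, so $L_yv'=y_3e_1$. Taking $L_y=E_{23}$ gives $v'_3=0$. Exchanging $e_3$ and $e_4$ keeps $\mathfrak l$ inside $\mathfrak u$ and returns us to the first situation, with $v'$ in place of $v$.

\smallskip\noindent\emph{Step 3: the contradiction.}
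Put $g_{ij}=g(e_i,e_j)$ and $M=L_{e_1}\ne0$. Then $Me_1=Me_2=0$. From \eqref{lsa}, \eqref{norm} and the symmetry in \eqref{sym} we obtain
\begin{align}
[M,L_y]&=L_{My},\label{i1}\\
g(e_2,L_yz)&=z_4\,g(e_1,y),\label{i2}\\
g(My,z)+g(y,Mz)&=g(e_1,L_yz).\label{i3}
\end{align}
Taking $y=e_4$, $z=e_2$ in \eqref{i2} gives $g_{12}=0$.

Suppose $g_{22}\ne0$. Taking $z=e_3$ in \eqref{i2} shows that every $L_y$ has zero $(2,3)$ entry. Hence $[\mathfrak l,\mathfrak l]\subset\langle E_{14}\rangle$, and \eqref{i1} gives $\im M\subset\langle e_2\rangle$. So $M=cE_{24}$. For $y=e_4$, equation \eqref{i1} reads $-cE_{14}=cE_{14}$. Thus $M=0$, a contradiction.

So $g_{22}=0$. Suppose that also $g_{11}=0$. The plane $\langle e_1,e_2\rangle$ is then isotropic at $0$ and is preserved by the linear parts of $N$. It is therefore isotropic on the open orbit $N\cdot0$, hence everywhere. This gives the excluded form (A).

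So $g_{11}\ne0$. By \eqref{i2}, $g(e_2,Me_4)=g_{11}$. Hence $Me_4\notin\langle e_1,e_2\rangle$, and we may take $e_3=Me_4$. Then $g_{23}=g_{11}$. Taking $z=e_1$ in \eqref{i3} gives $g(My,e_1)=0$. So $Me_3=ce_2$ for some $c$, and $M=cE_{23}+E_{34}$. Write $L_{e_4}e_3=\alpha e_1+\beta e_2$. By \eqref{i1}, $L_{e_3}=[M,L_{e_4}]$, so $L_{e_3}e_3=-ce_1$. Taking $y=z=e_3$ in \eqref{i3} gives $2cg_{23}=-cg_{11}$, so $c=0$. Thus
\[
M=E_{34},\qquad L_{e_3}=-\alpha E_{14}-\beta E_{24},\qquad L_{e_3}e_4-L_{e_4}e_3=-2\alpha e_1-2\beta e_2 .
\]
For $y=e_3$, $z=e_4$, equation \eqref{lsa} now reads $\beta E_{14}=-2\alpha E_{34}-2\beta E_{14}$. So $\alpha=\beta=0$ and $L_{e_3}=0$. This is the final contradiction.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{equiv}}

Propositions \ref{allnull} and \ref{nullform} show that every potential on $\C^4$ has the form (A) or (B). The converse follows from the determinant formulas at the start of the proof of Proposition~\ref{nullform}. This proves Theorem~\ref{main}.

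\begin{proof}[Proof of Theorem \ref{equiv}]
In case (B), $\nabla f=(x_4,u_{x_2},u_{x_3},x_1+u_{x_4})$. For each fixed $x_4$, the map $(u_{x_2},u_{x_3})$ is injective by (F1) and \eqref{iso}. So $\nabla f$ is injective, and is an automorphism by (F4).

In case (A), the first two components of $\nabla f$ are $P$ and $Q$. The last two are affine in $(x_1,x_2)$, with coefficient matrix the transposed Jacobian matrix of $(P,Q)$. So, over any field, $\nabla f$ is an automorphism if and only if $(P,Q)$ is.

Now let $f$ be a counterexample over $K$. Its coefficients generate a finitely generated field $K_0$, which we embed in $\C$. Invertibility of a Keller map is unaffected by field extension, because its formal inverse is unique. So over $\C$, $f$ has the form (A) and not the form (B). In particular there is a plane $W$ that is isotropic for every $g_x$.

This plane is unique. Let $W'$ be another. If $W\cap W'=0$, then $f$ is quadratic, hence of the form (B). If $W\cap W'=\C v$, then $\partial_vf$ is constant along the hyperplane $W+W'$. It is then a polynomial in one linear form, hence affine, and again $f$ has the form (B).

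Therefore $W$ is stable under $\operatorname{Aut}(\C/K_0)$, and so is defined over $K_0$. A linear change over $K_0$ puts $f$ in the form (A). The Keller map $(P,Q)$ is not invertible, and has degree at most $\deg f-1$. Conversely, a counterexample $(P,Q)$ to $\JC_2$ of degree $d$ gives the counterexample $x_1P+x_2Q$ to $\HC_4$, of degree $d+1$.
\end{proof}

\section{Lorentzian signature: proof of Theorem \ref{lor}}

It suffices to find a real isotropic translation. Indeed, in \eqref{iso} the Hessian of $u$ in $y=(x_2,\dots,x_{n-1})$ is then positive definite with constant determinant, so (F2) gives \eqref{lorform}. From $\nabla f$ one recovers $x_n$, then $y$, then $x_1$, by polynomial formulas.

We use induction on $n$. The induction hypothesis is needed only in Step 2, and not when $n=2$.

\medskip\noindent\textbf{Step 1.} \emph{A null Lorentzian potential has a real isotropic translation.}

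We may assume that $f$ is not quadratic. A one-parameter subgroup of $SO(n-1,1)$ defined over $\R$ has weights $(a,0,\dots,0,-a)$. So by (F3), at each real point $x$, the Taylor terms of degree $\ge3$ are all divisible by a real linear form $\xi$ whose kernel is degenerate for $g_x$. In particular $\xi$ divides the leading form of $f$. There are thus finitely many possible $\xi$ up to scale, and one of them serves for a Zariski dense set of points.

For this $\xi$, at every point of $\C^n$, the restriction of $f^{(3)}$ to $\ker\xi$ is zero and the restriction of $g$ is degenerate. So $g_x|_{\ker\xi}$ depends only on $s=\xi(x)$. Its kernel is a line. This line is spanned by $v(s)=g_{p(s)}^{-1}\xi$, where $p(s)$ parametrizes a real line with $\xi(p(s))=s$. The polynomial $\partial_{v(s)}f$ is constant on $\{\xi=s\}$. By Lemma~\ref{hyper}, $v(0)$ is a real isotropic translation.

\medskip\noindent\textbf{Step 2.} \emph{If $\partial_1^2f$ is a constant $\epsilon$, then $f$ has a real isotropic translation.}

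For $n=4$ this is the constant-pivot situation of Liu \cite{Liu}, whose arguments we follow when $\epsilon\le0$; see also \cite{Ni}. In this step write $y=(x_2,\dots,x_n)$.

Suppose $\epsilon=0$, so that $f=x_1Q(y)+R(y)$ with $dQ$ nowhere zero. The orthogonal complement of an isotropic vector is positive semidefinite. So $x_1\Hess Q+\Hess R$ is positive semidefinite on $\ker dQ$ for all real $x_1$. Hence $\Hess Q$ vanishes on $\ker dQ$. The real level sets of $Q$ are therefore closed and totally geodesic. Their components are disjoint hyperplanes, and so are parallel. Thus $Q=\partial_1f$ is a polynomial in one linear form, hence affine, as required.

Otherwise rescale so that $\epsilon=\pm1$. Completing the square gives
\[
f=\tfrac\epsilon2z^2+R(y),\qquad z=x_1+\epsilon P(y),\qquad g=\epsilon\,dz^2+h_z,
\]
where $h_z=\Hess R+z\Hess P$. So $\det h_z$ is a nonzero constant, independent of $y$ and $z$. If $\epsilon=-1$, then $h_z$ is positive definite for all real $z$. Hence $\Hess P=0$, and $f$ is quadratic by (F2).

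Let $\epsilon=1$, so that $h_z$ has signature $(n-2,1)$. It suffices to find a real isotropic translation $v$ of $R$ such that $\partial_vP$ is constant. For then $v-(\partial_vP)e_1$ kills $z$ and is an isotropic translation of $f$.

Suppose $R$ and $P$ are quadratic. The matrix $M=(\Hess R)^{-1}\Hess P$ is nilpotent, since $\det(1+zM)=1$. If $M=0$, then $f$ is quadratic. Otherwise any nonzero $v\in\ker M\cap\im M$ will do, because $M$ is self-adjoint for $\Hess R$.

Now suppose $d=\max(\deg R,\deg P)\ge3$. Then $n\ge3$. By induction, for each real $z$ the potential $R+zP$ has the form \eqref{lorform}. Let $\xi_z$ be the linear part of the last coordinate in that form. The degree-$d$ part $R_d+zP_d$ is divisible by $\xi_z^2$. For $d\ge4$ this is clear from \eqref{lorform}. For $d=3$ it holds because an affine family of positive definite matrices over $\R$ is constant.

It follows that one linear form $\xi$ is proportional to $\xi_z$ for infinitely many $z$. This is clear if $R_d$ and $P_d$ are linearly dependent. Otherwise every $\xi_z$ divides the fixed nonzero one-form $P_d\,dR_d-R_d\,dP_d$.

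So $h_z|_{\ker\xi}$ is degenerate for infinitely many $z$, and hence for all $z$. It is then positive semidefinite for all real $z$, which forces $\Hess P|_{\ker\xi}=0$. Choose $z_0$ with $\xi_{z_0}$ proportional to $\xi$. Let $v\in\ker\xi$ be the real isotropic translation of $R+z_0P$ with $h_{z_0}(v,\cdot)=\xi$. Then $\Hess P(v,\cdot)=\rho(y)\xi$ for a polynomial $\rho$, and
\[
h_z(v,\cdot)=\bigl(1+(z-z_0)\rho(y)\bigr)\xi .
\]
This is never zero, so $\rho=0$. Thus $v$ has the required properties.

\medskip\noindent\textbf{Step 3.} \emph{Every Lorentzian potential is null.}

Suppose not. Take a real $f$ as in Proposition~\ref{degen}, and fix $I_f\ne0$. By Lemma~\ref{known}, $f$ has no real isotropic translation. Take a Levi decomposition $H(f)=N\rtimes S$ over $\R$. The reductive group $S$ fixes a real point. Take it as the origin, and remove the affine part of $f$.

A nonzero nilpotent element of $\mathfrak{so}(n-1,1)$ has rank two, and its image contains a nonzero real isotropic vector. The same is true of the generator of a nontrivial $\R$-split torus. So Lemma~\ref{ranktwo} has two consequences. First, $X\mapsto X(0)$ is injective on $\mathfrak n$. Second, the reductive group $S_0=(S\cap\ker\chi)^\circ$ contains no nontrivial $\R$-split torus. Hence $S_0(\R)$ is compact. It is Zariski dense in $S_0$.

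Let $\mathcal A=\R[x]^N$. Since $N$ is unipotent, its rational invariants are quotients of polynomial invariants. By Rosenlicht's theorem, $\mathcal A$ has transcendence degree $n-\dim N$. For nonconstant $P\in\mathcal A$, the polynomial
\[
\widehat P(x)=\int_{S_0(\R)}P(\gamma x)^2\,d\gamma
\]
is nonconstant and is invariant under $N$ and $S_0$.

Suppose $S=S_0$. Then $\mathcal A=\R$, since $H(f)$ has no nonconstant invariants. The linear parts of $N$ fix a real vector $v\ne0$. So $\partial_v^2f\in\mathcal A$ is constant, and Step 2 gives a contradiction.

Otherwise $\chi$ is a nontrivial character of $S$ defined over $\R$. Then $S$ is generated by $S_0$ and a central one-parameter subgroup $\lambda$, defined over $\R$, with $\chi(\lambda(t))=t^\nu$ and $\nu>0$. The weight spaces of weight greater than $\nu/2$ span a real isotropic subspace, which has dimension at most one. So in a real basis the weights are
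\[
\mu_1,\ \nu/2,\dots,\nu/2,\ \mu_n,\qquad \mu_1+\mu_n=\nu,\quad \mu_1\ge\mu_n .
\]
By \eqref{semi}, $I_f$ has negative weight. So $\mu_n<0$ and $x_n$ divides $I_f$. A connected unipotent group fixes each irreducible factor of an invariant, so $x_n\in\mathcal A$. Also $x_n^2$ is $S_0$-invariant, because $S_0(\R)$ is compact and commutes with $\lambda$.

If a nonconstant $P\in\mathcal A$ had weight $j\ge0$, then $\widehat P^{\,|\mu_n|}x_n^{2j}$ would be a nonconstant $H(f)$-invariant. So every nonconstant weight vector in $\mathcal A$ has negative weight, and is divisible by $x_n$. By induction on the degree, $\mathcal A=\R[x_n]$.

Thus $\dim N=n-1$ and $\{X(0):X\in\mathfrak n\}=\ker x_n$. Let $X\in\mathfrak n$ be the unique field with $X(0)=e_1$. Its linear part raises weights by $\mu_1$. But $\mu_n+\mu_1=\nu$ is not a weight, and adding $\mu_1$ to any other weight gives more than $\mu_1$. So $X$ is constant, and $e_1$ is a real translation. It is isotropic because $2\mu_1\ne\nu$. This contradiction proves Step 3.

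\medskip
Steps 1 and 3 prove Theorem~\ref{lor}.\qed

\end{document}
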